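\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newcommand{\bk}{\Bbbk}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\hgt}{ht}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
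\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Moduli of CY pairs of regularity at most one]{Moduli spaces for boundary polarized Calabi--Yau pairs of regularity at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension and for arbitrary rational coefficients, the degenerations of regularity at most one of a bounded family of boundary polarized CY pairs have an asymptotically good moduli space. No seminormalization is needed, and the bound on the regularity is sharp. For surfaces the condition on the regularity is vacuous, and the moduli space is projective with ample Hodge line bundle. For surface pairs $(X,D)$ we also remove the boundedness hypothesis: every connected component of the moduli stack has such a moduli space.
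\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

KSBA theory and K-stability provide compact moduli spaces for pairs whose log canonical class is positive or negative. On the wall between the two theories lie the \emph{boundary polarized CY pairs}. These are the projective slc pairs $(X,B+D)$ with $K_X+B+D\sim_\bQ0$ and $D$ ample. By \cite{ABB}, after fixing numerical invariants, they form an algebraic stack $\fM$ that satisfies the valuative criteria expected of a stack with a proper good moduli space. However, even its irreducible components need not be of finite type. The appropriate substitute, introduced in \emph{loc.\ cit.}, is an \emph{asymptotically good moduli space}. This is a morphism $\cM\to M$ to an algebraic space such that $\cM$ is an increasing union of open substacks, each having $M$ as its good moduli space.

The unboundedness is governed by the \emph{regularity} of a pair, which is the dimension of the dual complex of a dlt modification of its normalization. It lies between $-1$ and $\dim X-1$. Good moduli spaces in regularity at most $0$ were constructed in \cite[Section 8]{ABB}. Beyond this range, asymptotically good moduli spaces were obtained for degenerations of $\bP^2$ in \cite{ABB}, and then for surfaces by Blum and Liu \cite[Theorems 1.1 and 6.1]{BL}. Besides the dimension, the latter result has three restrictions:
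\begin{itemize}
\item the stack is replaced by its seminormalization;
\item the coefficients of $B$ lie in $\{\frac12,\frac23,\frac34,\dots\}\cup\{1\}$;
\item only the closure of a finite type substack of $\fM$ is considered.
\end{itemize}
In another direction, \cite{BFMT} uses Hodge theory to construct normal projective compactifications of moduli spaces of CY varieties in all dimensions. These are not constructed as moduli spaces of the degenerate objects.

\subsection{Main results}
Our first theorem removes all three restrictions for pairs $(X,D)$, which is the setting of \cite[Theorem 1.1]{BL}. It removes the first two for pairs $(X,B+D)$. Closures are always taken stack theoretically and may be non-reduced.

\begin{thm}\label{t:surface}
Assume that $\fM$ parametrizes surface pairs. Let $\cM\subset\fM$ be either
\begin{enumerate}
\item[(a)] the closure of a finite type substack, with arbitrary rational coefficients, or
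\item[(b)] an entire connected component of $\fM$ on which $B=0$.
\end{enumerate}
Then $\cM$ has an asymptotically good moduli space $M$, which is a projective scheme. Moreover:
\begin{enumerate}
\item $M(\bk)$ is the set of S-equivalence classes in $\cM(\bk)$.
\item The K-moduli and KSBA substacks of $\cM$ induce projective morphisms $M^{\rm K}\to M\leftarrow M^{\rm KSBA}$.
\item The Hodge line bundle descends to an ample $\bQ$-line bundle on $M$.
\end{enumerate}
\end{thm}

The space of \cite{BL}, when defined, is the seminormalization of $M$. The existence statement in (a) is a special case of a result in all dimensions. Write $\cM^{\le i}\subset\cM$ for the open substack of pairs of regularity at most $i$.

\begin{thm}\label{t:main}
Let $\cM\subset\fM$ be the closure of a finite type substack, in any dimension and with arbitrary rational coefficients. Then $\cM^{\le1}$ has an asymptotically good moduli space $M$, which is a separated algebraic space of finite type. Statements (1) and (2) of Theorem \ref{t:surface} hold for $\cM^{\le1}$. If $\cM=\cM^{\le1}$, then $M$ is proper.
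\end{thm}

The last condition can sometimes be read off from the coefficients.

\begin{cor}\label{c:threefold}
The closure of a bounded family of threefold pairs $(X,cD_1)$, with $D_1$ integral and $1/c\notin\bZ$, has a proper asymptotically good moduli space. This applies to the pairs $(\bP^3,\frac4dS)$, where $S$ is a smooth surface of degree $d\geq5$ and $4\nmid d$.
\end{cor}

\subsection{Sharpness}
Neither the bound on the regularity nor the boundedness hypothesis can be dropped from Theorem \ref{t:main}.

\begin{thm}\label{t:sharp}
In dimension three, there exist
\begin{enumerate}
\item a closure $\cM=\cM^{\le2}$ of a finite type substack with no asymptotically good moduli space;
\item a connected component $\cM$ of $\fM$ such that $\cM^{\le1}$ has no asymptotically good moduli space.
\end{enumerate}
\end{thm}

Examples as in (1), built from abelian surfaces, were announced in \cite{ABB} and \cite[Section 1.4]{BL}. Ours are built from elliptic curves. They also show that the Hodge line bundle need not be ample in Theorem \ref{t:main}. We do not settle whether Theorem \ref{t:surface}(b) holds when $B\neq0$, or whether the spaces in Corollary \ref{c:threefold} are projective.

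\subsection{Sketch of proof}
As in \cite{ABB,BL}, we exhaust the stack by open substacks with good moduli spaces and show that these spaces stabilize. Those papers bound the Gorenstein index, and deduce stabilization from a bijection on points together with seminormality. We replace both steps.

Extending the toric degenerations of \cite[Section 5]{BL}, we first degenerate a pair of regularity one to a \emph{fan pair}. Each component of a fan pair has a $\bG_m^2$-action whose moment polygon is a triangle with a vertex at the origin. All further degenerations come from subdividing the corresponding cones. It therefore suffices to understand what happens when a cone $\langle e_-,e_+\rangle$ is subdivided along $e_-+e_+$.

The subdivided pair has a new one-parameter subgroup $\la$. The key result is that, if the cone is thin enough, then the deformations of this pair that are attracted to it by $\la$ form a single reduced orbit. Hence the locus where the new wall persists is a $\Theta$-stratum, in the sense of \cite{HL}, that is cut out set-theoretically by one equation. This gives the existence of the good moduli spaces, and also shows that the maps between them are closed immersions. For surfaces with $B=0$, a computation of obstructions shows that these maps are isomorphisms for the entire stack.

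\subsection{Structure of the paper}
Section \ref{s:prelim} collects background and defines the height of a pair, which replaces the Gorenstein index. Section \ref{s:fan} constructs fan pairs, and Section \ref{s:wall} analyzes a single subdivision. Theorems \ref{t:main}, \ref{t:surface}, and \ref{t:sharp} are proved in Sections \ref{s:agm}, \ref{s:surface}, and \ref{s:examples}, respectively.

\section{Preliminaries}\label{s:prelim}

We work over an algebraically closed field $\bk$ of characteristic $0$ and put $\bk[\ep]=\bk[\ep]/(\ep^2)$. Algebraic spaces are quasi-separated.

\subsection{Pairs and their moduli}
A \emph{pair} will mean a boundary polarized CY pair $(X,B+D)$ with a marking $B=\sum a_iB_i$, $D=cD_1$. We denote it by $X$, and call the $B_i$ and $D_1$ the \emph{marked divisors}. A \emph{piece} of $X$ is a connected component of its normalization, with the conductor added to $B$. A pair is determined by its pieces and the gluing involution $\tau$ of the normalized conductor \cite[Section 5.1]{Kol13}.

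Let $\fM=\cM(\chi,N,\mathbf a,c)$ be the stack of \cite[Definitions 2.27 and 2.31]{BL}. In its families the marked divisors are K-flat, $N(K+B+D)$ is relatively trivial, and the sheaves $\omega^{[p]}(pB+qD_1)$ with $p\mathbf a$ integral are flat and commute with base change. We use the following results of \cite{ABB}; see also \cite[Theorems 2.32 and 2.34, Remark 2.42]{BL}. All DVRs are essentially of finite type over $\bk$.
\begin{itemize}
\item $\fM$ is algebraic, locally of finite type, and has affine diagonal. It is S-complete and $\Theta$-reductive, and satisfies the existence part of the valuative criterion for properness.
\item Write $X\rightsquigarrow X_0$ if $X$ has a test configuration whose central fiber is the pair $X_0$. This relation is transitive. Having a common degeneration is an equivalence relation, called \emph{S-equivalence}, and two $\bk$-points are S-equivalent exactly when their closures meet. Two limits of the same one-parameter family are S-equivalent.
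\item The regularity is upper semicontinuous and constant on S-equivalence classes. It is the same for $X$ and for each of its pieces.
\end{itemize}

Set $R(X)=\bigoplus_{q\geq0}H^0(X,qD_1)$. We view its homogeneous elements as rational functions. By \cite[Theorem 1.7]{Fuj}, $H^1(X,L)=0$ for a $\bQ$-Cartier Mumford divisor $L$ with $L-K_X-B$ ample. Hence $R(X)$ is flat in families and commutes with base change.

\subsection{Test configurations}
A test configuration of $X$ is the $\Proj$ of the Rees algebra $\bigoplus F^jt^{-j}$ of a filtration $F$ of $R(X)$, and $R(X_0)=\operatorname{gr}_FR(X)$.

An \emph{lc place} of a normal pair $Y$ will mean a $\bZ$-valued valuation $a\ord_E$, with $a\geq0$, of log discrepancy zero. The lc places are the integral points of a cone complex of dimension $\reg(Y)+1$. By \cite[Proposition 4.9]{ABB} and \cite[Lemma 2.23]{BL}, the test configurations of $Y$ correspond exactly to the filtrations
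\begin{equation}\label{e:filt}
F^jR(Y)=\{a \mid v_i(a)\geq j\text{ for all }i\},
\end{equation}
where $v_1,\dots,v_l$ are lc places. Each component of the central fiber is induced by one of the $v_i$.

A test configuration of $X$ normalizes to test configurations of its pieces. Conversely, test configurations of the pieces glue if the induced test configuration of the normalized conductor is $\tau$-equivariant \cite[Lemma 5.11]{BL}. The degeneration of a subvariety is given by the image of $F$ in its homogeneous coordinate ring. In particular, a prime divisor $C$ degenerates trivially if the $v_i$ are non-negative on $R(Y)$ and include a positive multiple of $\ord_C$.

\begin{lem}\label{l:torus}
Let $Y$ be a normal pair with a faithful action of a torus $T$.
\begin{enumerate}
\item $\Aut^0(Y)$ is a torus, and it fixes every lc place.
\item For each cocharacter $\xi$ of $T$, the valuation $\wt_\xi$ is an lc place. We have $\dim T\le\reg(Y)+1$, and equality holds exactly when there are no other lc places.
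\item If $v_i$ in \eqref{e:filt} is non-trivial on $\bk(Y)^T$, then $T\times\bG_m$ acts with finite kernel on the corresponding component of the central fiber.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Omega$ be a rational $N$-canonical form with divisor $-N(B+D)$. It is an eigenvector for the linear algebraic group $\Aut(Y)$. A subgroup $\bG_a$ would make $Y$ birational to some $\bA^1\times S$, with $\Omega$ having a pole of order $2N$ at infinity. This is impossible as $Y$ is lc. The lc places are monomial on an equivariant log resolution, so (1) holds.

Birationally, $Y=T\times S$ and $\Omega=x^u(d\log x)^{N}\otimes\Omega_S$, and log canonicity forces $u=0$. So the lc places of $Y$ are the invariant valuations whose restriction to $\bk(S)$ is an lc place of $\Omega_S$. This gives (2). For (3), an eigenfunction $a\in\bk(Y)$ of weight $u$ gives an eigenfunction $t^{-v_i(a)}a$ of weight $(u,v_i(a))$ on the component. These weights span a lattice of rank $\dim T+1$.
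\end{proof}

\subsection{Charts}\label{ss:charts}
Let $\cM\subset\fM$ be a closed substack. A \emph{chart} of $\cM$ at $X$ is a representable \'etale morphism $\pi:[\Spec A/T]\to\cM$, where $T$ is a torus and $A$ is of finite type, together with a $\bk$-point $w$ with closed orbit and an isomorphism $\pi(w)\simeq X$. The identity component of the stabilizer of $w$ is $\Aut^0(X)$. Charts exist by Lemma \ref{l:torus} and \cite[Theorem 1.1]{AHR}.

To \emph{shrink} a chart is to invert an element of $A^T$ that does not vanish at $w$. In this way one can remove any closed invariant subset that does not contain $w$.

A morphism $[\bA^r/\bG_m^r]\to\cM$ sending the origin to $X$ lifts to an equivariant map $(\bA^r,0)\to(\Spec A,w)$. Indeed, it lifts formally because $\pi$ is \'etale, and $[\bA^r/\bG_m^r]$ is coherently complete \cite[Theorem 1.3]{AHR}. Such lifts are unique, also over $\bk[\ep]$, because the diagonal of $\pi$ is an open immersion.

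\subsection{Height}
\begin{defn}
The \emph{height} $\hgt(X)$ is the supremum of $1/v(D_1)$ over the lc places $v$ of pieces of $X$ with $v(D_1)>0$. It is $0$ if there are none.
\end{defn}

The \emph{slope} of a $\bG_m$-action on $X$ is the infimum of $j/q$ over the weights $j$ of $H^0(X,qD_1)$ with $q>0$. It is the minimum of the slopes of the pieces, and is locally constant in families with a fiberwise action. The central fiber of \eqref{e:filt} has slope $-\max v_i(D_1)$. Therefore
\begin{equation}\label{e:slope}
\hgt(X)\geq1/a\quad\text{if $X$ has a test configuration whose central fiber has slope $-a<0$.}
\end{equation}

\begin{prop}\label{p:height}
The height is finite and upper semicontinuous on $\fM$.
\end{prop}

\begin{proof}
On a log resolution, $v(D_1)$ is linear and non-negative on each cone of lc places. So the height is computed by a divisor of coefficient one on the resolution. Taking log resolutions in families shows that it is a finite constructible function.

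Now take a family over a DVR. After a finite base change, the height of the generic fiber is computed by an lc place $v$ of a piece, and we may replace the family by the corresponding component of its normalization. By $\Theta$-reductivity, the test configuration of $v$ extends over the DVR. Hence the special fiber has a test configuration of slope $-v(D_1)$, and \eqref{e:slope} applies.
\end{proof}

\section{Fan pairs}\label{s:fan}

In this section, we describe the S-equivalence classes of pairs of regularity at most one. Throughout, $r=\reg(X)+1\le2$.

\subsection{Definition}
We call $X$ \emph{split} if $\dim\Aut^0(Y)=r$ for every piece $Y$. In this case $R=R(Y)=\bigoplus R_u$ is also graded by the character lattice $\Lambda$ of $\Aut^0(Y)$. Let $P_Y\subset\Lambda_{\mathbb R}$ be the closure of the set of $u/q$ such that $u$ is a weight of $H^0(Y,qD_1)$. This is a rational polytope of dimension $r$ containing $0$. Let $\sigma_Y$ be the cone that it spans. For $u\in\sigma_Y$ and a rational cone $\sigma\subset\sigma_Y$, put
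\[
\|u\|=\inf\{a>0\mid u\in aP_Y\},\qquad R_\sigma=\bigoplus_{u\in\sigma}R_u,\qquad Y_\sigma=\Proj R_\sigma .
\]
The ring $R_\sigma$ is normal. By \eqref{e:filt} and Lemma \ref{l:torus}, the test configurations of $Y$ are given by
\[
F^jR=\bigoplus_{g(u)\geq j}R_u,\qquad\text{where }g=\min(\xi_1,\dots,\xi_l)\text{ and }\xi_i\in\Lambda^\vee .
\]
The pieces of the central fiber are the $Y_\sigma$, where $\sigma$ runs over the domains of linearity of $g$, and $R(Y_\sigma)=R_\sigma$.

A \emph{wall} of $Y$ is a subvariety $Y_\rho$, where $\rho$ is a facet of $\sigma_Y$. If it is a divisor, then its valuation is $\wt_\xi$ for the primitive inner normal $\xi$ of $\rho$. Every conductor component is a wall, since its valuation is an lc place that is non-negative on $R$. It is a split pair whose lattice is $\Lambda\cap\xi^\perp$.

\begin{defn}
A \emph{fan pair} is a split pair for which each $P_Y$ is a simplex with $0$ as a vertex.
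\end{defn}

\subsection{Degenerations}
For surfaces, Steps 1 and 2 of the next proof recover \cite[Theorem 5.9]{BL}. Step 1 is taken from \cite[Proposition 4.1]{BL}.

\begin{thm}\label{t:fan}
Every pair of regularity at most one degenerates to a fan pair.
\end{thm}

\begin{proof}
We may assume $r\geq1$, and we may replace $X$ by a degeneration at any time.

\emph{Step 1: a one-parameter subgroup $\mu$ that is non-trivial on every piece.} If $X$ is normal, degenerate by a non-trivial lc place. Otherwise, use on each piece the valuations $\ord_C$ of its conductor components. The conductor degenerates trivially, so these test configurations glue. In the second case the weights of $\mu$ are non-negative.

\emph{Step 2: a split degeneration.} We may assume $r=2$. If $X$ is still normal, we conclude by Lemma \ref{l:torus}. Otherwise, repeating Step 1, we may assume that $\mu$ has non-negative weights. By Lemma \ref{l:torus}(3), it suffices to choose lc places on each piece $Y$ that are non-trivial on $\bk(Y)^\mu$ and whose test configurations glue.

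Call a conductor component \emph{fixed} if $\mu$ acts trivially on it, and \emph{moving} otherwise. The involution $\tau$ preserves the two types. The valuation of a moving component is non-trivial on $\bk(Y)^\mu$. A fixed component $C\subset Y$ is not contained in $D$, so $C=\Proj R(Y)^\mu$. Thus it is normal, it is the only fixed component on $Y$, and $\bk(C)=\bk(Y)^\mu$. It is a pair of regularity $0$, and its lc places are the restrictions of those of $Y$ by the proof of Lemma \ref{l:torus}. Finitely many of them are primitive. By the Koll\'ar--Shokurov connectedness theorem for the log Fano pair $(C,B_C)$, at most one primitive lc place $w$ has $w(D)=0$. Let $W(C)=\{w\}$ if there is one, and let $W(C)$ be the set of all primitive lc places otherwise.

Fix a sufficiently divisible $k>0$. On a piece $Y$ we use the following valuations.
\begin{itemize}
\item If there is no fixed component, use $\ord_{C'}$ for the moving components $C'$.
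\item If there is a fixed component $C$ and no moving one, use one invariant extension of $kw$ for each $w\in W(C)$.
\item Suppose that both types occur. Each $\ord_{C'}$ restricts to a non-trivial lc place of $C$ that is non-negative on $R(Y)^\mu$. So $W(C)=\{w\}$ and this restriction is a multiple of $w$. Use the multiples of the $\ord_{C'}$ that restrict to $kw$.
\end{itemize}
Moving components degenerate trivially, and a fixed component $C$ degenerates by the valuations $kW(C)$. Since $W(C)$ is intrinsic to the pair $C$, the test configurations glue.

\emph{Step 3: a fan pair.} Let $X$ be split, and use $g=-k\|\cdot\|$ on every piece. On a conductor component this induces the test configuration given by the same intrinsic formula, so we can glue. The domains of linearity of $g$ are the cones over the facets of $P_Y$ that do not contain $0$.
\end{proof}

A \emph{subdivision} $\Sigma$ of a fan pair with $r=2$ is a finite rational subdivision of each cone $\sigma_Y$.

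\begin{prop}\label{p:subdiv}
Let $X$ be a fan pair.
\begin{enumerate}
\item If $r\le1$, then every degeneration of $X$ is isomorphic to $X$.
\item If $r=2$, then the central fiber of a test configuration of $X$ is a fan pair $X_\Sigma$ that depends only on the subdivision $\Sigma$ into domains of linearity. Every subdivision occurs.
\item If $r=2$, then $\hgt(X)=\max\|e\|$, where $e$ runs over the primitive generators of the cones $\sigma_Y$.
\end{enumerate}
\end{prop}

\begin{proof}
The function $g$ is linear on a ray. So the test configuration is a product on each conductor component, and on each piece if $r\le1$. Hence the old walls are still glued by $\tau$. Adjacent pieces $Y_\sigma$ and $Y_{\sigma'}$ are glued by the identity of $Y_{\sigma\cap\sigma'}$. The complement of the new walls in $Y_\sigma$ is an open subset of $Y$, and this determines the marked divisors. To realize $\Sigma$, take functions $g$ with the given domains of linearity that vanish on $\partial\sigma_Y$. They glue, since the conductor degenerates trivially.

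For (3), let $e,e'$ generate $\sigma_Y$. Then $\wt_\xi(D_1)=\max\{0,-\xi(e)/\|e\|,-\xi(e')/\|e'\|\}$, and we can choose $\xi$ with $\xi(e)=-1$ and $\xi(e')\geq0$.
\end{proof}

\subsection{Fine fan pairs}
Let $r=2$. We will subdivide until no deformation has its weight in the interior $\sigma^\circ$ of a cone $\sigma$. This requires two finiteness statements.

A deformation of a Mumford divisor $G\subset Z$ inside $Z\times\Spec\bk[\ep]$ is obtained, at the generic points of $G$, by multiplying a local equation by $1+\ep\theta$. It is determined by the rational section $\theta$ of $\cO_Z(G)/\cO_Z$, which we call its \emph{normal section}.

\begin{lem}\label{l:poles}
Let $G$ be a marked divisor on a piece $Y$ of a fan pair. There is an $\Aut^0(Y)$-equivariant coherent sheaf $\cN_G$ of rational sections of $\cO_Y(G)/\cO_Y$ with the following property. If an invariant open subset of $(Y,G)$ is also an open subset of $(Z,G_Z)$ for a pair $Z$, then on this subset the normal section of every K-flat deformation of $G_Z$ lies in $\cN_G$.
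\end{lem}

\begin{proof}
Choose finitely many general linear projections $\pi_i:Y\to\bP^{\dim Y}$ such that each point $p\in G$ is, for some $i$, the only point of $G$ in its fiber. They are \'etale at the generic points of $G$ and birational on $G$. K-flatness requires push-forwards under finite projections to be Cartier, and it is a local property \cite[Definition 2, comment (8)]{Kol19}. So the push-forward of the deformation by $\pi_i$ has an equation $h+\ep h'$ at $\pi_i(p)$, and $\theta=\pi_i^*(h'/h)$ near $p$. Thus $\mathfrak c\,\theta\subset\cO_G$, where
\[
\textstyle\mathfrak c=\cO_Y\big(-G-\sum_i(\pi_i^*\pi_{i*}G-G)\big).
\]
The same holds for the sum $\mathfrak c'$ of the translates of $\mathfrak c$, which equals $\cO_Y(-G)$ at the generic points of $G$. Take $\cN_G=\mathcal Hom(\mathfrak c',\cO_G)$.
\end{proof}

For a piece $Y$ with $\sigma=\sigma_Y$ and $R=R(Y)$, put
\[
I=\bigoplus_{u\in\sigma^\circ}R_u,\qquad U=\Spec R\setminus V(I),\qquad Y^\circ=Y\setminus V(I).
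\]
So $Y^\circ$ is the complement of the two walls. A homogeneous function with weight in $\sigma$ has no pole along a wall. Since $R$ is normal, it follows that
\begin{equation}\label{e:OU}
\cO(U)_u=R_u\quad\text{for }u\in\sigma .
\end{equation}

\begin{lem}\label{l:finite}
Let $E$ be a finitely generated $(\Lambda\times\bZ)$-graded $R$-module. Then $H^*(U,E)_{(\chi,0)}=0$ for all but finitely many $\chi\in\sigma\cap\Lambda$. If $R$ and $E$ vary in a flat family over a base of finite type, then one finite set works for all fibers.
\end{lem}

\begin{proof}
Work over the base ring. Let $\xi_1,\xi_2$ be the inner normals of $\sigma$. By the Mayer--Vietoris sequence, it suffices to prove the vanishing for $E$ and for its local cohomology along $R_{\xi>0}$, where $\xi\in\{\xi_1,\xi_2,\xi_1+\xi_2\}$. For $E$ it is clear. By Serre's theorems, the local cohomology vanishes in large $\xi$-degree and is finitely generated over $R_{\xi=0}$ in each $\xi$-degree. Hence its part with $\xi\geq0$ and $q=0$ is finite over the base and involves finitely many weights. In the remaining weights the \v Cech complex is an acyclic bounded complex of flat modules, so it is acyclic on each fiber.
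\end{proof}

Write $T^1(U)$ for the space of first order deformations of $U$.

\begin{defn}
A fan pair with $r=2$ is \emph{fine} if every piece satisfies the following.
\begin{enumerate}
\item[(F1)] The cone $\sigma$ is unimodular, and its two walls are not glued to each other.
\item[(F2)] For every rational ray $\rho$ through $\sigma^\circ$, the elements of $I$ with weight in $\rho$ have no common zero on $U$.
\item[(F3)] For $\chi\in\sigma^\circ$, we have $T^1(U)_{(\chi,0)}=0$ and $H^0(Y^\circ,\cN_G)_\chi=0$ for each marked divisor $G$. Here $\cN_G$ is some sheaf on $Y^\circ$ with the property in Lemma \ref{l:poles}.
\end{enumerate}
\end{defn}

\begin{prop}\label{p:fine}
Every fan pair with $r=2$ has a fine subdivision. A unimodular subdivision of a fine fan pair is fine, and does not change $U$ and $Y^\circ$.
\end{prop}

\begin{proof}
If $\sigma'\subset\sigma$ and $a$ has weight in the interior of $\sigma'$, then $R_{\sigma'}[a^{-1}]=R[a^{-1}]$. So once (F2) holds, it persists under subdivision and $U$ does not change. This gives the second statement.

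The weights of the homogeneous elements that do not vanish at a given point of $\Spec R$ span a cone generated by weights of generators of $R$. So subdividing along the weights of the generators achieves (F2).

Next, fix a homogeneous presentation of $R$. The conormal sequence of the resulting embedding exhibits $T^1(U)$ as an extension of subquotients of $H^1(U,E_0)$ and $H^0(U,E_1)$, where $E_0$ and $E_1$ are the free modules dual to the generators and relations. By Lemma \ref{l:finite}, only finitely many $\chi$ violate (F3), and we subdivide along them. Finally, a unimodular subdivision that cuts every cone satisfies (F1).
\end{proof}

Let $X$ be fine and $m\geq\hgt(X)$. We write $X_m$ for the subdivision of $X$ along all primitive vectors $e$ with $\|e\|\le m$. Then $\hgt(X_m)\le m$, and by Proposition \ref{p:subdiv}:
\begin{equation}\label{e:cofinal}
\text{every pair S-equivalent to $X$ degenerates to $X_m$ for }m\gg0 .
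\end{equation}
The function $\|\cdot\|$ is linear on each cone. So if the new vectors are inserted in order of increasing $\|e\|$, then each one is the sum of the two generators of the cone that it cuts. This is the usual construction of Farey sequences. In particular, all the intermediate pairs are fine.

\subsection{Boundedness}
We call a closed substack $\cM\subset\fM$ \emph{S-bounded} if some finite type substack meets every S-equivalence class in $\cM^{\le1}(\bk)$.

\begin{prop}\label{p:bounded}
If $\cM$ is S-bounded, then $\cM^{\le0}$ is of finite type. Moreover, there are an integer $m_0$ and a fine fan pair $X$ of height at most $m_0$ in each class of regularity one such that, for each $m\geq m_0$, all the pairs $X_m$ lie in one finite type substack.
\end{prop}

\begin{proof}
Let $S\to\cM^{\le1}$ be a finite type scheme meeting every class. By noetherian induction, we may assume that $S$ is integral and freely replace it by a variety dominating it. Apply Theorem \ref{t:fan} to the geometric generic fiber and spread out. We obtain a family of fan pairs in the same classes, whose pieces form families with constant tori and polytopes.

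If $r\le1$, then every member of these classes degenerates to a fiber of this family by Proposition \ref{p:subdiv}(1). So it lies in any open substack containing the family, and the first statement follows.

If $r=2$, then the presentations of the rings $R(Y)$ and the sheaves $\cN_G$ spread out flatly. By the uniformity in Lemma \ref{l:finite}, the proof of Proposition \ref{p:fine} gives one subdivision that is fine on all fibers. The resulting pairs $X$ form a bounded family. For fixed $m$, spreading out the degenerations $X\rightsquigarrow X_m$ shows the same for the $X_m$.
\end{proof}

\section{Removing a wall}\label{s:wall}

In this section, we compare the deformations of a fine fan pair before and after one subdivision. The outcome is Proposition \ref{p:chart}.

Fix a fine fan pair $X$ and a piece $Y$, and keep the notation $\sigma,R,I,U$. Let $e_-,e_+$ be the generators of $\sigma$, and put
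\[
e_0=e_-+e_+,\qquad\rho=\langle e_0\rangle,\qquad\sigma_\pm=\langle e_0,e_\pm\rangle,\qquad Y_\pm=Y_{\sigma_\pm}.
\]
Define $\la_\pm\in\Lambda^\vee$ by $\la_\pm(e_\pm)=0$ and $\la_\pm(e_\mp)=1$, and set
\[
\ell=\la_+-\la_-,\qquad\la=\min(\la_-,\la_+).
\]
Then $\la=\la_\pm$ on $\sigma_\pm$, and $\ell\geq0$ on $\sigma_-$. The function $\la$ on $Y$, together with the zero function on the other pieces, defines the \emph{standard} test configuration $\cX$ of $X$. Denote its central fiber by $X'$, and write $\la$ also for the induced one-parameter subgroup of $\Aut(X')$.

A \emph{framed} test configuration is a test configuration together with an equivariant identification of its central fiber with $(X',\la)$. We can \emph{rescale} a framing by composing it with an element of $\la$.

\subsection{First order rigidity}

\begin{prop}\label{p:first}
Every deformation of $\cX$ over $\bk[\ep]$, as a framed test configuration, becomes trivial after rescaling the framing by $\la(1+h\ep)$ for some $h\in\bk$.
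\end{prop}

\begin{proof}
The filtration of $R(X)$ has $F^0=R(X)$ and $F^1=I$. The deformation gives a filtered deformation of $R(X)$ whose associated graded ring is trivialized. Choose a splitting compatible with this trivialization. The product becomes $ab+\ep\gamma(a,b)$ for a symmetric cocycle $\gamma$ of degree zero, which is \emph{positive} in the sense that $\gamma(F^i,F^j)\subset F^{i+j+1}$. We may change $\gamma$ by
\[
\partial d(a,b)=d(ab)-a\,d(b)-d(a)b
\]
for any linear $d$ of degree zero with $d(F^j)\subset F^{j+1}$. We call such $d$ positive as well. Rescaling the framing changes $\gamma$ by a multiple of $\partial\la$, where $\la$ acts on $R_u$ as multiplication by $\la(u)$.

\emph{Step 1: the restriction of $\gamma$ to $I\times I$.} Its homogeneous components are positive cocycles, so we may assume that it is non-zero and has a single weight $\chi\in\Lambda$.

Let $K$ be the ring of homogeneous fractions of $R$, and write $I_\rho$ and $I_\pm$ for the parts of $I$ with weights in $\rho$ and $\sigma_\pm$. Every non-zero homogeneous element of $I$ divides a non-zero element of $I_\rho$. So $K$ is obtained from either $I_+$ or $I_-$ by inverting the non-zero homogeneous elements of $I_\rho$. In particular, $\ell$ takes all integer values on the weights of $I$. As $\Spec R$ is generically smooth, $\gamma=\partial d$ for some $d:I\to K$ of weight $\chi$.

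If $\chi\in\sigma^\circ$, then by (F3) we can choose $d$ with values in $\cO(U)$. By \eqref{e:OU} it maps $I$ to $I$, and it is positive.

Otherwise we may assume $\la_+(\chi)\le0$. Then positivity forces $\gamma$ to vanish on $I_+\times I_+$. So $d|_{I_+}$ extends to a derivation of $K$. After subtracting it, $d|_{I_+}=0$. Let $a\in I_-$ have weight $u$, and let $b\in I_+$ have weight $u'$ with $u+u'\in\sigma_+$. Then
\[
\gamma(a,b)=-d(a)\,b .
\]
By (F2) these $b$ have no common zero on $U$, so $d(a)\in\cO(U)$. If $d(a)\neq0$, then positivity gives $\la_+(u+u'+\chi)>\la_-(u)+\la_+(u')$, that is,
\begin{equation}\label{e:pos}
\la_+(u+\chi)>\la_-(u).
\end{equation}
If $\la_-(\chi)>0$, then \eqref{e:pos} gives $\la(u+\chi)>\la(u)$. So $d$ maps $I$ to $I$ and is positive.

If $\la_-(\chi)\le0$, then $d|_{I_-}$ is also a derivation, and it kills $I_\rho$. Hence $d(a)=\ell(u)ha$ for a fixed non-zero $h\in K$ of degree $(\chi,0)$, and $h\in\cO(U)$ by (F2). Taking $\ell(u)=1$ in \eqref{e:pos} shows that $\la_+(\chi)=0$. By symmetry $\la_-(\chi)=0$. So $\chi=0$ and $h\in\bk$ by \eqref{e:OU}. Thus $d=h(\la_+-\la)$ and $\gamma=-h\,\partial\la$.

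\emph{Step 2: the ring $R(X)$.} By Step 1 we may assume $\gamma(I,I)=0$. Let $R^0\subset R(X)$ be the complement of $I$ on which $\la$ vanishes. For $a\in R^0$, the cocycle identity shows that $\gamma(a,\cdot):I\to I$ is $I$-linear. It is therefore multiplication by a fraction $d(a)$, which lies in $R$ by normality. Testing positivity on $I_\rho$ shows that $d(a)\in I$. Extend $d$ by zero on $I$ and add $\partial d$ to $\gamma$. Then $\gamma(R(X),I)=0$. The cocycle identity now says that each value $\gamma(a,b)\in I$ annihilates $I$, so $\gamma=0$.

\emph{Step 3: the marked divisors.} The underlying deformation of $\cX$ is now trivial. Let $\theta$ be the normal section of a marked divisor $G$ at $t=1$. It spreads out equivariantly to a section that vanishes at $t=0$. So $\theta=0$ on the pieces other than $Y$, which degenerate trivially.

Away from the new wall, $\cX$ is the product test configuration of $\la_\pm$ near $Y_\pm$. There a term of $\theta$ of weight $j$ under $\la_\pm$ spreads out with the factor $t^j$, so only $j>0$ can occur. A normal section along the wall $\la_\pm=0$ has negative weights, so $\theta$ vanishes along the walls. On $Y^\circ$ both conditions apply. Hence the weights of $\theta\in H^0(Y^\circ,\cN_G)$ lie in $\sigma^\circ$, and $\theta=0$ by (F3).
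\end{proof}

\subsection{Equivariant test configurations}

\begin{prop}\label{p:global}
Let $\cZ$ be a framed test configuration of a pair $Z$. Assume that the action on $X'$ of a subtorus $H\subset\Aut^0(X')$ of corank one extends to a fiberwise action on $\cZ$. Then either $Z\simeq X'$, or $\cZ\simeq\cX$ as framed test configurations after a rescaling.
\end{prop}

\begin{proof}
Let $W$ be a piece of $Z$ and $\cY$ its induced test configuration. Since $\la\geq0$, the valuations defining $\cY$ are non-negative on $R(W)$. If $\la$ acts trivially on a component of $\cY_0$, then one of them is trivial, and so is $\cY$. Thus all pieces of $X'$ other than $Y_\pm$ come from trivial test configurations. There are two cases.

\emph{Case 1: $Y_+$ and $Y_-$ come from different pieces.} Let $W$ be the piece that gives $Y_+$. We claim that $W\simeq Y_+$. Granting this and the symmetric statement, $Z$ is a fan pair with as many pieces as $X'$. Then $Z\simeq X'$ by Proposition \ref{p:subdiv}.

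The filtration $F$ of $\cY$ is given by a single valuation $v$. The center $V(F^1)$ of $v$ degenerates trivially, to the image of the old wall of $Y_+$. If that wall is a divisor, then $v$ is a multiple of the order of vanishing along a divisor on $W$, so $\cY_0$ is generically regular along it. The new wall $Y_\rho$ is not glued to itself. Hence the demi-normal scheme $\cY_0$ is normal and equals $Y_+$.

Two components of $\cZ$ meet along $Y_\rho$, so $Y_\rho$ lies in the limit of a conductor component $C\subset W$. This limit is a union of divisorial walls. It does not contain the old wall as a component, since otherwise $C=V(F^1)$ would degenerate trivially to that wall. So the limit is supported on $Y_\rho$.

By $\Theta$-reductivity, the test configuration of $\ord_C$ extends over $\bA^1$. We obtain a $\bG_m^2$-equivariant family over $\bA^2_{t,t'}$ that equals $\cY$ over $t'=1$. Over $t=0$ it is a test configuration of $Y_+$, given by a concave function $g$ on $\sigma_+$. Its filtration is the limit of the filtration by $\ord_C$. The valuation of $Y_\rho\subset Y_+$ is $\wt_{-\ell}$, so $0\le g\le-\ell$. The ideal spanned by the weights with $g\geq1$ defines the flat limit of $C$. Hence $g(e_+)\neq0$, and so $g(e_+)=1$ by integrality. Concavity now gives $g=-\ell$.

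Lift the family over $\bA^2$ to a chart at $Y_+$ of the moduli stack containing $Y_+$. A coordinate dual to a tangent vector of weight $\chi$ pulls back to a multiple of $t^{\la_+(\chi)}t'^{-\ell(\chi)}$. So it can depend on $t$ only if $\chi\in\sigma_+\cap\sigma^\circ$. But there are no non-zero tangent vectors of such a weight. Indeed, the deformation of $R_{\sigma_+}$ is trivial on $U$ by (F3), and the trivialization preserves $R_{\sigma_+}$ by \eqref{e:OU}. The normal sections of the marked divisors vanish on $Y^\circ$ by (F3), and along the walls because $\chi\in\sigma_+$. Hence the family does not depend on $t$, and $W\simeq Y_+$.

\emph{Case 2: $Y_+$ and $Y_-$ come from one piece $W$.} A cocharacter of $\Aut^0(X')$ amounts to a choice of an integer for each generator of each cone, with equal values on glued walls. By (F1), the values on $e_-,e_0,e_+$ are arbitrary. So $H$ acts on $Y_-\sqcup Y_+$, and hence on $W$, through a torus of rank at least two. Thus $W$ is split.

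It follows that $\cY$ is given by a concave function $g$ with two domains of linearity $\sigma'_\pm=\langle e'_0,e'_\pm\rangle$. The framing gives isomorphisms $\alpha_\pm:R(W)_{\sigma'_\pm}\to R_{\sigma_\pm}$ that agree on the common ray. They match $e'_0,e'_\pm,g$ with $e_0,e_\pm,\la$ and preserve $\|\cdot\|$. By unimodularity, $e'_-+e'_+=ke'_0$ for an integer $k$. Since $g$ is concave and not linear, $k\geq1$. Since $P_W$ is convex,
\[
k\|e_0\|\le\|e_-\|+\|e_+\|=\|e_0\|.
\]
So $k=1$, and we can identify the lattices of $W$ and $Y$.

The maps $\alpha_\pm$ extend to graded isomorphisms of the rings of homogeneous fractions that agree where $\ell=0$. Hence $\alpha_+=h^{\ell(u)}\alpha_-$ in weight $u$, for a fraction $h$ of degree $(0,0)$. Let $a,b\in R(W)$ have weights $u\in\sigma_-$ and $u'\in\sigma_+$ with $u+u'\in\sigma_+$. Then
\[
h^{\ell(u)}\alpha_-(a)\alpha_+(b)=\alpha_+(ab)\in R .
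\]
By (F2) and normality, $h$ is regular on $U$, and so $h\in\bk^\times$. Rescaling the framing, we may assume $h=1$. Then $\alpha_\pm$ define a filtered isomorphism $R(W)\simeq R$ that respects the framings.

We have identified the normalizations of $\cZ$ and $\cX$. The marked divisors agree, because they are torus invariant and have the same limits. The gluing involutions agree, because they agree on the central fiber and the conductors degenerate trivially. Therefore $\cZ\simeq\cX$.
\end{proof}

\subsection{Local structure of the stack}

\begin{prop}\label{p:chart}
Let $\cM\subset\fM$ be a closed substack containing $X$, and let $(\pi,w)$ be a chart of $\cM$ at $X'$. After shrinking the chart, there is a $T$-eigenvector $f\in A$ such that:
\begin{enumerate}
\item the map $A^T\to(A_f)^T$ is surjective;
\item $\Spec A_f$ has a closed orbit over the image of $w$ in $\Spec A^T$, and $\pi$ maps it to $X$;
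\item every pair parametrized by $V(f)$ has height at least $\|e_0\|$.
\end{enumerate}
\end{prop}

\begin{proof}
Grade $A=\bigoplus A_j$ by $\la$. We choose the sign so that graded maps $A\to\bk[t]$ sending the origin to $w$ give framed test configurations. Let $\mathfrak n\subset A_0$ be the ideal of $w$, and set $Q=A/(\mathfrak n+A_{<0})A$. By Section \ref{ss:charts}, a point of $\Spec Q$ over $\bk$ or $\bk[\ep]$ is determined by its framed test configuration. The standard one gives a point $y\neq w$. By Proposition \ref{p:first}, $\Spec Q$ is smooth of dimension one at $y$. So $y$ defines an isolated reduced point of $\Proj Q$.

The torus $\Aut^0(X')$ acts on the projective scheme $\Proj Q$. A fixed point is represented by a point $y'$ whose stabilizer has corank one. Thus $\pi(y')\not\simeq X'$, and Proposition \ref{p:global} shows that $y'$ lies in the $\la$-orbit of $y$. Every connected component of $\Proj Q$ contains a fixed point. Therefore $\Proj Q$ is a single reduced point.

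At the generic point of the new wall, $\cX$ has the form $x_1x_2=t$, because $\ell$ takes the values $\pm1$ on weights of $I$. So $\cX$ is non-trivial to first order, and there is a $T$-eigenvector $f\in A_1$ with $f(y)\neq0$.

Consider the projective morphism $\Proj A_{\geq0}\to\Spec A_0$. Its fiber over $\mathfrak n$ is supported at $y$. After shrinking, $f$ has no zeros on $\Proj A_{\geq0}$. Then $V(f)=V(A_{>0})$ as sets, and $A_0\to(A_f)_0$ is finite. Since $f^jA_{-j}\subset\mathfrak n$ for $j>0$, we have
\[
(A_f)_0/\mathfrak n(A_f)_0=(Q_f)_0=\bk .
\]
By Nakayama's lemma, $A_0\to(A_f)_0$ is surjective after shrinking again. Taking $T$-invariants gives (1). The orbit $Ty$ is the preimage in $\Spec A_f$ of the closed orbit of $\mathfrak n$ in $\Spec A_0$, which gives (2).

For (3), shrink so that the fixed locus of $\la$ is connected. The slope of $\la^{-1}$ is constant on this locus, with value $-\max_{P_Y}\la=-1/\|e_0\|$. Each point of $V(A_{>0})$ has a limit under $\la^{-1}$, so \eqref{e:slope} applies.
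\end{proof}

\section{Asymptotically good moduli spaces}\label{s:agm}

In this section, we prove Theorem \ref{t:main}. For a closed substack $\cM\subset\fM$, let $\cU_m\subset\cM^{\le1}$ be the locus of pairs of height at most $m$. By Proposition \ref{p:height}, these substacks are open and exhaust $\cM^{\le1}$.

\subsection{Existence and stabilization}

\begin{thm}\label{t:stab}
Let $\cM$ be S-bounded. The following hold for $m'\geq m\gg0$.
\begin{enumerate}
\item $\cU_m$ is of finite type and has a separated good moduli space $M_m$, whose $\bk$-points are the S-equivalence classes in $\cM^{\le1}(\bk)$.
\item The map $M_m\to M_{m'}$ is a bijective closed immersion.
\item It is an isomorphism if $\cM$ is reduced or is the closure of a finite type substack.
\end{enumerate}
\end{thm}

\begin{proof}
Take $m_0$ and the pairs $X$ from Proposition \ref{p:bounded}. Increase $m_0$ so that $\cM^{\le0}\subset\cU_{m_0}$, and let $m'\geq m\geq m_0$.

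Fix a chart at $X_{m'}$. We remove the walls with $m<\|e\|\le m'$ one at a time, in order of decreasing $\|e\|$. By Proposition \ref{p:chart}(2), each step produces a chart at the next pair. By Proposition \ref{p:chart}(1), shrinking the new chart can be achieved by shrinking the original one. At the end, we shrink so that the chart at $X_m$ maps into $\cU_m$. Taking the product of the eigenvectors and using Proposition \ref{p:chart}(3), we get $f\in A$ such that
\begin{equation}\label{e:local}
\pi^{-1}(\cU_m)=[\Spec A_f/T],\qquad A^T\to(A_f)^T\text{ is surjective,}
\end{equation}
and the closed orbit of $\Spec A_f$ over $w$ maps to $X_m$.

Let $Z\in\cU_m(\bk)$ have regularity one. By \eqref{e:cofinal}, it degenerates to some $X_{m'}$. Lifting this test configuration gives a point of $\Spec A_f$ that maps to $Z$ and has the same image as $w$ in $\Spec A^T$. Hence $Z$ specializes to $X_m$. By Proposition \ref{p:bounded}, $\cU_m$ is of finite type.

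By \eqref{e:cofinal}, the above charts and $\cM^{\le0}$ cover $\cM^{\le1}$. So \eqref{e:local} shows that the open immersion $\cU_m\to\cM^{\le1}$ is affine. The stack $\cM^{\le1}$ is S-complete and $\Theta$-reductive, since test configurations preserve the regularity. The same then holds for $\cU_m$, because the complement of a closed point in a regular surface is not relatively affine. By \cite[Theorem A]{AHLH}, a finite type stack with affine diagonal and these two properties has a separated good moduli space. Each S-equivalence class contains exactly one closed point of $\cU_m$, namely $X_m$ or the fan pair of Proposition \ref{p:subdiv}(1). This proves (1) and the bijectivity in (2).

The map $M_m\to M_{m'}$ is an isomorphism over the image of the saturated open substack $\cM^{\le0}$. Consider a closed point $X_{m'}$ of $\cU_{m'}$, and let $G$ be its automorphism group. By \cite[Theorem 4.12]{AHR}, \'etale locally on $M_{m'}$ the map $\cU_{m'}\to M_{m'}$ has the form $[\Spec A/G]\to\Spec A^G$. Apply \eqref{e:local} with $T=G^0$. Multiplying translates, we can do the shrinking by a $G$-invariant function. The map $M_m\to M_{m'}$ is then locally given by $A^G\to(A_f)^G$. This is surjective by \eqref{e:local}, which proves (2).

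If $\cM$ is reduced, then so is $M_{m'}$. If $\cM$ is the closure of a finite type substack, then $\cU_m$ is schematically dense in $\cU_{m'}$ for $m\gg0$, so $M_m$ is schematically dense in $M_{m'}$. In both cases (3) follows from (2).
\end{proof}

\subsection{Closures of bounded families}
The next proof borrows the change of marking from \cite[Proposition 3.12]{BL}.

\begin{prop}\label{p:closure}
The closure $\cM$ of a finite type substack $\cM^\circ\subset\fM$ is S-bounded.
\end{prop}

\begin{proof}
Choose $d\geq2$ such that $dD_1$ is very ample for all pairs in $\cM^\circ$. Rewriting $cD_1$ as $\frac cd(dD_1)$ defines a finite morphism $\Phi:\fM\to\fM'$ to another moduli stack \cite[Proposition 2.33]{BL}. The KSBA substack of $\fM'$ is open and proper \cite[Theorem 2.37]{BL}. Let $\cM'$ be its closure. Every pair in $\cM'$ is S-equivalent to a KSBA limit, so $\cM'$ is S-bounded. By Theorem \ref{t:stab}, there is a morphism $\cM'^{\le1}\to M'$ that is a good moduli space on $\cU'_m$ for $m\gg0$.

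Moving $dD_1$ in its linear system shows that $\Phi$ maps the points of $\cM$ into $\cM'$. Fix $m\gg0$ that also bounds the height on $\Phi(\cM^\circ)$. A pair $Z\in\cM^{\le1}(\bk)$ is the special fiber of a family over a DVR with generic fiber in $\cM^\circ$. This family gives a map from the DVR to $M'$. Good moduli space morphisms satisfy the existence part of the valuative criterion \cite[Theorem A.8]{AHLH}, and $\Phi$ is finite. So, after a finite base change, the generic fiber also has a limit in the finite type stack $\cM\cap\Phi^{-1}(\cU'_m)$. This limit is S-equivalent to $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:closure} and Theorem \ref{t:stab}, the spaces $M_m$ stabilize to a space $M$. The maps $\cU_m\to M$ glue to an asymptotically good moduli space whose $\bk$-points are the S-equivalence classes. If $\cM=\cM^{\le1}$, then the valuative criterion for $\fM$ shows that $M$ is proper.

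The K-moduli and KSBA substacks of $\cM$ have projective good moduli spaces \cite[Theorems 2.37 and 2.39]{BL}. Their intersections with $\cM^{\le1}$ are saturated. So these have quasi-projective good moduli spaces $M^{\rm K}$ and $M^{\rm KSBA}$, which map to $M$ by universality. Take a one-parameter family in one of the two substacks that has a limit in $M$. It has a limit in $\cU_m$, which is S-equivalent to its K-moduli or KSBA limit. Hence the latter has regularity at most one. The two maps are therefore proper, and so projective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:threefold}]
It suffices to exclude regularity two. By Lemma \ref{l:torus}, repeatedly degenerating a piece of such a pair and normalizing leads to a toric pair. Its boundary is the reduced toric boundary. Since $D\neq0$ shares no component with the conductors, $1$ is a multiple of $c$. This contradicts the hypothesis.
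\end{proof}

\section{Surface pairs}\label{s:surface}

In this section, all pairs have dimension two, so $\fM=\fM^{\le1}$. To prove Theorem \ref{t:surface}(b), we show that a connected component with $B=0$ is S-bounded and that its nilpotent structure stabilizes.

\subsection{Boundedness of connected components}

\begin{lem}\label{l:III}
In a family of surface pairs of regularity one over an irreducible variety, all closed fibers are S-equivalent.
\end{lem}

\begin{proof}
By \cite[Corollary 5.12]{BL}, the geometric generic fiber degenerates to the base change of a pair $X_0$ over $\bk$. Spread this out and restrict it to a cover of a general curve through a given point. By $\Theta$-reductivity, the fiber over that point degenerates to a limit of the constant family $X_0$. So it is S-equivalent to $X_0$.
\end{proof}

Assume $B=0$. Let $r>N$, and let $p\in X$ be a point at which the index of $K_X$ is divisible by $r$. Then $p\in D$, so $p$ is not an lc center of $X$. By \cite[Section 4]{KSB}, the index one cover at $p$ is smooth, Du Val, normal crossing, or a pinch point. As in \cite[Theorem 3.5]{BL}, write it as $\{F=0\}\subset\bA^3$, where the action is linear and $F$ is an eigenvector. Let $\nu_r(p)$ be the dimension of the $\mu_r$-fixed subspace of $\bA^3$, minus one if $F$ is $\mu_r$-invariant. This is the rank of the invariant part of the cotangent complex, so it does not depend on the embedding. Since the fixed points on the cover are isolated, $\nu_r(p)\in\{0,-1\}$.

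\begin{lem}\label{l:nu}
Assume $B=0$.
\begin{enumerate}
\item For $r>N$, the existence of a point with $\nu_r=0$ is an open and closed condition on $X$.
\item If $X$ has a point of index $r>2N$ with $\nu_r=-1$, then $\reg(X)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The condition is constructible, so consider a family over a smooth curve $S$. The points whose index is divisible by $r$ form a closed subset that is finite over $S$. Locally it is the image of the fixed locus $\{F=0\}\cap((\bA^3)^{\mu_r}\times S)$ in the index one cover of the family. The function $\nu_r$ is locally constant on it. Where $\nu_r=0$, this locus has dimension at least one and so dominates $S$.

(2) Here $F$ is invariant and no coordinate is, so $F$ has multiplicity two. The group $\mu_r$ acts faithfully on the dualizing sheaf, through the determinant. Suppose that $F=x^2+g(y,z)$ with $g$ of multiplicity at least three. Then $r$ is even and $-1\in\mu_r$ has determinant $-1$. It is not a reflection, since it fixes no curve on the cover. So it acts as $-\mathrm{id}$ and $g$ has no cubic term. This contradicts the list above.

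Hence the quadratic part of $F$ has rank at least two. By the equivariant Morse lemma, the singularity is $\{xy=z^{dr}\}$ or $\{xy=0\}$ modulo $\frac1r(a,-a,1)$, with $a$ prime to $r$.

In the first case, the toric valuation with weights $(\alpha,dr\beta-\alpha,\beta)$ has log discrepancy $\beta$ with respect to $X$. There is an integral one centered at $p$ with $\beta=1/r$, and there are at least two with $\beta=2/r$. So two distinct divisors over $p$ have log discrepancy less than $1/N$. The log discrepancies of $(X,D)$ lie in $\frac1N\bZ$, so both are lc places. In the second case, the same argument gives an lc place centered at a point of the conductor. In either case, the connectedness theorem gives $\reg(X)=1$.
\end{proof}

\begin{prop}\label{p:component}
A connected component $\cM$ of $\fM$ with $B=0$ is S-bounded.
\end{prop}

\begin{proof}
By Lemma \ref{l:nu}(1), the set of $r$ for which there is a point with $\nu_r=0$ is the same finite set for all pairs in $\cM$. By Lemma \ref{l:nu}(2), the index of $K_X$ is then bounded on $\cM^{\le0}$. So $\cM^{\le0}$ is of finite type \cite[Proposition 2.35]{BL}, and its closure $\cM'$ is S-bounded by Proposition \ref{p:closure}.

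By Lemma \ref{l:III}, each irreducible component of $\cM$ that is not contained in $\cM'$ lies in a single S-equivalence class. Any two points of $\cM$ are joined by a finite chain of irreducible components. Hence either every class meets $\cM'$, or $\cM'$ is empty and there is only one class.
\end{proof}

\subsection{Obstructions}
The localization used in the next proof is modeled on the cotangent cohomology of Stanley--Reisner rings \cite{AC}.

\begin{prop}\label{p:inj}
In Proposition \ref{p:chart}, assume that $\cM$ is a connected component of $\fM$ parametrizing surfaces with $B=0$. Then $A^T\to(A_f)^T$ is bijective after shrinking.
\end{prop}

\begin{proof}
Let $\Gamma=\bigoplus_{p,q\in\bZ}H^0(X',pK_{X'}+qD_1)$. For each summand, either $H^0$ or $H^1$ of the sheaf vanishes. So an infinitesimal deformation of the pair $X'$ gives a flat graded deformation of $\Gamma$ and a lift of the equation of $D_1$, and is determined by these.

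Conversely, such data give a deformation of the pair; compare \cite[Section 3]{Hac}. Indeed, removing the irrelevant locus from $\Spec\Gamma$ and dividing by $\bG_m^2$ gives a Gorenstein stack. It has coarse space $X'$, agrees with $X'$ in codimension one, and is deformed along with $\Gamma$. Since $H^1(\cO_{X'})=0$, the isomorphisms $\omega\simeq\cO(1,0)$ and $\cO(N,Nc)\simeq\cO$ lift. The sheaves $\cO(p,q)$ push forward to flat sheaves that commute with base change, and the lifted equation defines a flat divisor.

We now compute the cotangent cohomology $T^i(\Gamma)$ in degree $(0,0)$ and positive $\la$-weight. The pieces $Y_\pm$ are toric, both of their walls lie in the conductor, and $D$ is the remaining reduced toric divisor. The invariant $2$-form trivializes $K_{X'}+D$ on $Y_-\cup Y_+$. We use it to view the following as anti-pluricanonical sections: the equation $s$ of $D$, and the monomials $x,y,z$ of weights $e_-,e_+,e_0$, each placed in the degree given by its pole order along $D$. It also gives a unit $\upsilon$ of degree $(1/c,1)$. A section of positive $\la$-weight is the same as a section on $Y_-\cup Y_+$ that vanishes on the old walls. Thus $z\in\Gamma$ and
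\[
\Gamma_{\la>0}=z\cdot\bk[x,y,z,s,\upsilon^{\pm1}]/(xy),\qquad\Gamma[z^{-1}]=\bk[x,y,z^{\pm1},s,\upsilon^{\pm1}]/(xy),
\]
where the $\la$-weight is the exponent of $z$. So $\Gamma\to\Gamma[z^{-1}]$ is bijective in positive weights. As $\Gamma$ has non-negative weights, its cotangent complex is represented by free modules generated in non-negative weights. Therefore
\[
T^i(\Gamma)_{\la>0}=T^i(\Gamma[z^{-1}])_{\la>0}.
\]
The ring $\Gamma[z^{-1}]$ is a hypersurface, so this vanishes for $i=2$. For $i=1$, its part of degree $(0,0)$ is spanned by the deformation $xy=\ep z$, because $\deg z=\deg x+\deg y$. Also, $H^0(X',D_1)$ has no positive weights by (F3).

Hence the positive part of the tangent space of $\fM$ at $X'$ has dimension one, and there are no obstructions of positive weight. So $\widehat\cO_{\Spec A,w}$ has an equivariant minimal presentation
\[
\bk[[f,z_1,\dots,z_e]]/(g_1,\dots,g_l),\qquad\deg f=1,\quad\deg z_i\le0,\quad\deg g_j\le0 .
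\]
Suppose that $a\in A_0$ and $f^ka=0$. Lift $a$ to a power series $\tilde a$ of degree $0$, and write $f^k\tilde a=\sum h_jg_j$ with $h_j$ homogeneous. Then $\deg h_j\geq k$, so $f^k$ divides $h_j$. Hence $a$ vanishes in the local ring at $w$. The kernel of $A_0\to(A_f)_0$ therefore generates an invariant ideal of $A$ whose support misses $w$, and we can remove this support by shrinking.
\end{proof}

\subsection{Proof of Theorem \ref{t:surface}}
In case (a), Theorem \ref{t:main} gives a proper asymptotically good moduli space satisfying (1) and (2). In case (b), Theorem \ref{t:stab} applies by Proposition \ref{p:component}. By Proposition \ref{p:inj}, the surjection in \eqref{e:local} is bijective, so $M_m\to M_{m'}$ is an isomorphism for $m'\geq m\gg0$. The proof of Theorem \ref{t:main} then gives the same conclusions.

For (3) we use the argument of Blum and Liu. The proofs of \cite[Proposition 6.5 and Theorem 6.9]{BL} establish the following statement, without using any condition on the coefficients. Let $\cU$ be a finite type open substack of a closed substack $\cM$ of surface pairs. Assume that $\cU$ contains $\cM^{\le0}$ and has a proper good moduli space with finitely many points of regularity one. Then the Hodge line bundle descends to an ample $\bQ$-line bundle on this space.

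These hypotheses hold for $\cU_m$ with $m\gg0$, the finiteness being Lemma \ref{l:III}. So the Hodge line bundle is ample on $M$, and $M$ is a projective scheme. \qed

\section{Examples}\label{s:examples}

\subsection{Infinitely many components}
The stack $\fM$ of surface pairs with $B=0$ can have infinitely many connected components, so Theorem \ref{t:surface}(b) has to be stated one component at a time.

For a prime $r\geq5$, take the toric surfaces of the triangles with vertices $0$, $(\frac ir,1)$, $(\frac{i+1}r,1)$, where $0\le i<r$. Glue them along their walls in the cyclic order $0,2,1,3,\dots,r-1$, and let $D$ be given by the top edges. The result has $K_X+D\sim0$ and $h^0(qD)=1+q(q+1)/2$, independently of $r$. The first gluing produces the singularity $\{xy=0\}/\frac1r(1,b,1)$ with $2b\equiv-1 \bmod r$, which has $\nu_r=0$. By Lemma \ref{l:nu}(1), different primes give different components.

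\subsection{Cones over ruled surfaces}
Let $E$ be an elliptic curve or a cycle of rational curves, and let $L_0,\dots,L_k$ be ample line bundles on $E$. Glue the surfaces $\bP(L_i\oplus L_{i+1})$ into a chain along the sections given by the $L_i$. Let $X(E;L_0,\dots,L_k)$ be the projective cone over this chain, with respect to the tautological polarization. Let $B$ be the cone over the two end sections and $D$ the divisor at infinity. This is a threefold pair with $K_X+B+D\sim0$, and the construction works in families.

Suppose that $E$ is smooth. Then we obtain a fan pair of regularity one. Subdividing a cone along $e_-+e_+$ inserts $L_i\otimes L_{i+1}$ between $L_i$ and $L_{i+1}$. The complements of the boundary in the pieces are the $\bG_m^2$-torsors over $E$ given by $(L_i,L_{i+1})$. By Proposition \ref{p:subdiv}, the set of these varieties depends only on the S-equivalence class. The kernel of the pullback from $\Pic^0(E)$ to the $i$-th torsor is generated by
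\[
\delta_i=\frac{d_{i+1}}{\gcd(d_i,d_{i+1})}\,L_i-\frac{d_i}{\gcd(d_i,d_{i+1})}\,L_{i+1},\qquad d_i=\deg L_i .
\]
A cyclic group has finitely many generators, and $\Aut(E)$ acts on $\Pic^0(E)$ through a finite group. So, for fixed $E$ and $k$,
\begin{equation}\label{e:finite}
(\delta_0,\dots,\delta_{k-1})\text{ takes finitely many values on each S-equivalence class.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
An asymptotically good moduli space is locally of finite type, and it identifies two $\bk$-points exactly when they are S-equivalent. Both facts follow from the corresponding properties of good moduli spaces.

(1) Let $\mathcal E\to S$ be a smooth elliptic surface with a section $p$ and an irreducible nodal fiber $E_0$, all other fibers being smooth. Blow up the diagonal in $\mathcal E\times_S\mathcal E$. This gives a family of curves $(E,p,q)$ over $\mathcal E$ with two smooth marked points. Its fiber over the node is a cycle of two lines, each containing one marked point. Let $\cM$ be the closure of the resulting family of pairs $X(E;2p+q,p+2q)$.

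We claim that the smooth points $q\in E_0$ all give S-equivalent pairs. The normalization of such a pair is the toric variety of the pyramid over $[0,3]\times[0,1]$. Its left and right facets are glued, and changing $q$ changes the gluing by an element of the torus of the left facet. Take the star subdivision of the rectangle at its center, using a concave function that vanishes on the boundary. This degenerates the conductor trivially, so it defines a test configuration of the glued pair. On the degenerate toric variety, piecewise linear functions can take arbitrary values at the four corners. So there are automorphisms that act arbitrarily on the left facet and trivially on the right one. Hence the central fiber does not depend on $q$, which proves the claim.

If $\cM\to M$ were an asymptotically good moduli space, then $\mathcal E\to M$ would contract $E_0$. By the rigidity lemma, it would contract the nearby fibers. This contradicts \eqref{e:finite}, because $\delta_0=p-q$.

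(2) Fix a smooth $E$, and let $\cM$ be the connected component containing a pair $X=X(E;L,L')$. For each $k$, this pair degenerates to some $X(E;L_0,\dots,L_k)$. Varying the $L_i$ gives an irreducible family in $\cM^{\le1}$ on which $(\delta_0,\dots,\delta_{k-1})$ takes every value in $\Pic^0(E)^k$. By \eqref{e:finite}, an asymptotically good moduli space of $\cM^{\le1}$ would have dimension at least $k$ at the image of $X$. Since $k$ is arbitrary, this is impossible.
\end{proof}

\begin{rem}
For a fixed smooth $E$, the pairs $X(E;2p+q,p+2q)$ with $q\in E$ form a complete curve on which the Hodge line bundle is trivial. By \eqref{e:finite}, this curve is not contracted in the moduli space of Theorem \ref{t:main}. So Theorem \ref{t:surface}(3) does not extend to dimension three.
\end{rem}

\end{document}
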